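\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ep}{\epsilon}

\begin{document}
\title[The Boltzmann Equation with Rough and Unbounded Data]{Global Classical Solutions of the Non Cut-off Boltzmann Equation with Large, Rough and Unbounded Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove existence, uniqueness and rapid decay of global classical solutions to the Boltzmann equation without angular cut-off, for initial data which are close to a Maxwellian only in the weak topology. The data have no regularity and may be unbounded. They lie in an arbitrarily large ball of a Gaussian weighted $L^p$ space with $p<\infty$, and they contain no vacuum. We treat $\T^n\times\R^n$ for all $n\ge2$, $s\in(0,1)$ and $-n<\gamma<2-2s$, which includes every inverse power law. The main step is local well-posedness for such data, with no closeness assumption. For bounded data with Gaussian tails and without vacuum, this answers the uniqueness question of Henderson, Snelson and Tarfulea.
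\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main results, and overall strategy}

This article is about the Cauchy problem for the \emph{Boltzmann equation}
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0)=F_0\ge0,
\end{equation}
where $x\in\T^n=(\R/2\pi\mathbb Z)^n$, $v\in\R^n$ and $n\ge2$. The collision operator is
$$
Q(G,F)=\int_{\R^n}dv_*\int_{\mathbb S^{n-1}}d\sigma\,B\,[G'_*F'-G_*F].
$$
Primes and stars indicate evaluation at $v_*$ and at
$$
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
$$
Gressman and Strain \cite{GS0,GS} proved that the Maxwellian $\mu=(2\pi)^{-n/2}e^{-|v|^2/2}$ is globally stable under perturbations which are small in a high order Sobolev space. Our purpose is to dispense with the derivatives, with boundedness, and with smallness in any strong norm.

\subsection*{The Collision Kernel}
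Let $\theta$ be the angle between $\sigma$ and $v-v_*$. We take $B=|v-v_*|^\gamma b(\cos\theta)$, symmetrized so that it is supported in $\theta\le\pi/2$, and we make two assumptions.
\begin{itemize}
\item For some $s\in(0,1)$ and $c_b>0$, the measurable function $b$ obeys
$$
c_b\theta^{-1-2s}\le\sin^{n-2}\theta\;b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},\qquad0<\theta\le\pi/2.
$$
\item The kinetic exponent obeys $-n<\gamma<2-2s$.
\end{itemize}
The inverse power laws in three dimensions have $\gamma=1-4s$, so all of them are covered.

The exponents $p<\infty$ and $\ep_0>0$ below depend only on $n,s,\gamma$. They are fixed in Section \ref{sec:main}. For $0<\delta<1$, we express the absence of vacuum as in \cite{HST}:
\begin{equation}\label{V}\tag{$V_\delta$}
\forall x_0\in\T^n\ \ \exists\,v_0,\ |v_0|\le1/\delta:\qquad F_0\ge\delta\ \text{ a.e. on }B_\delta(x_0)\times B_\delta(v_0).
\end{equation}
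Our initial data belong to
$$
\cK(a,A,\delta)=\big\{F_0\ge0:\ \|e^{a|v|^2}F_0\|_{L^p(\T^n\times\R^n)}\le A,\ F_0\text{ satisfies \eqref{V}}\big\}.
$$
This set is weakly compact, as one sees by passing to a convergent subsequence of the centers $v_0$.

By a \emph{solution} on $[0,T]$ we mean a distributional solution $F\ge0$ of \eqref{BE} such that, for some $c>0$, the function $H=e^{c|v|^2}F$ satisfies
\begin{equation}\label{class}
H\in C([0,T];L^2_{x,v})\cap L^2_{\rm loc}((0,T];L^2_xH^s_v),\qquad\sup_{0<t\le T}t^{\ep_0}\|H(t)\|_{L^\infty}<\infty .
\end{equation}
A global solution is a solution on every $[0,T]$. We normalize the conserved quantities by
\begin{equation}\label{cons}
\int_{\T^n\times\R^n}dx\,dv\,(1,v,|v|^2)(F_0-\mu)=0.
\end{equation}

\begin{theorem}[Main Theorem]\label{main}
Fix $a>1/4$, $A>0$, $\delta\in(0,1)$ and $K,\ell,\rho\ge0$. There is an $\eta_0>0$ with the following property. If $F_0\in\cK(a,A,\delta)$ satisfies \eqref{cons} and
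$$
\|F_0-\mu\|_{H^{-1}(\T^n\times\R^n)}\le\eta_0,
$$
then \eqref{BE} has a unique global solution. It is $C^\infty$ for $t>0$. Writing $F=\mu+\sqrt\mu f$, we have for $t\ge1$ and some $\lambda>0$
$$
\|f(t)\|_{H^K_\ell}\lesssim e^{-\lambda t}\ \text{ if }\gamma+2s\ge0,\qquad\|f(t)\|_{H^K_\ell}\lesssim(1+t)^{-\rho}\ \text{ if }\gamma+2s<0.
$$
\end{theorem}

For example, let $\varrho\in L^p(\T^n)$ have mean one and a positive lower bound. The theorem applies to $F_0=\varrho(jx)\mu(v)$ for all large integers $j$. These data may be unbounded on every ball in $x$, and their relative entropy may be as large as we please. Also, $H^r(\T^n)\subset L^p(\T^n)$ for $r=\frac n2-\frac np$, so on the Sobolev scale fewer than $n/2$ spatial derivatives are needed.

Theorem \ref{main} rests on the following result for large data.

\begin{theorem}[Local well-posedness]\label{local}
Fix $0<a'<a$, $A>0$ and $\delta\in(0,1)$. There is a $T>0$ such that, for each $F_0\in\cK(a,A,\delta)$, \eqref{BE} has a unique solution on $[0,T]$. For $0<t\le T$ it is smooth, and $e^{a'|v|^2}F(t)$ is a Schwartz function. If $F_0^j\rightharpoonup F_0$ weakly in $\cK(a,A,\delta)$, then $e^{a'|v|^2}(F^j-F)(t)\to0$ in the Schwartz topology for $0<t\le T$.
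\end{theorem}

We point out what is not proved here. Our $p$ is computable but large, whereas the scaling $F\mapsto\lambda F(\lambda t,\lambda x,v)$ suggests that the critical exponent in $x$ is $n$. We have not been able to remove \eqref{V}. The condition $a>1/4$ asks for slightly more decay than \cite{GS}, where the weight is $e^{|v|^2/4}$ and $\gamma$ has no upper bound. Finally, $\eta_0$ is obtained by compactness.

\subsection{Function spaces}
Let $\ang v=\sqrt{1+|v|^2}$ and $\|u\|_{q,\ell}=\|\ang v^\ell u\|_{L^q(\T^n\times\R^n)}$. We omit $\ell$ when it is zero, and $(\cdot,\cdot)$ is the $L^2$ pairing. Single bars denote norms in $v$ alone. Fractional derivatives are measured by
$$
Du(v)=\Big(|u(v)|^2+\int_{|y|\le1}dy\,\frac{|u(v+y)-u(v)|^2}{|y|^{n+2s}}\Big)^{1/2}.
$$
Pointwise, $D(\psi u)(v)\lesssim|\psi|_{C^1(B_1(v))}Du(v)$, and so $D(\ang v^\ell u)\approx\ang v^\ell Du$. We abbreviate $L^2_xH^{\pm s}_v$ to $H^{\pm s}_v$; then $\|Du\|_2\approx\|u\|_{H^s_v}$. The Schwartz space on $\T^n\times\R^n$ is $\cS$. The Fourier variables of $(x,v)$ are $(k,\eta)$. We fix a smooth radial function $0\le\chi\le1$ which equals one on $B_1$ and is supported in $B_2$, and we put
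$$
Y=\partial_t+v\cdot\nabla_x,\qquad J=(I-\Delta_v)^{-1}.
$$
The norm in Theorem \ref{main} is that of \cite{GS}:
$$
\|f\|_{H^K_\ell}^2=\sum_{|\alpha|+|\beta|\le K}\|\mathsf w^{\ell-|\beta|}\partial_x^\alpha\partial_v^\beta f\|_2^2,
$$
where $\mathsf w=\ang v$ if $\gamma+2s\ge0$, and $\mathsf w=\ang v^{-\gamma-2s}$ otherwise.

\subsection{Historical Discussion}
We will use the following form of the global theory.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{GS}}]\label{GSthm}
Let $\gamma>-n$, $K\ge2\lfloor\frac n2+1\rfloor$ and $\ell,\rho\ge0$. Suppose that $F_0=\mu+\sqrt\mu f_0\ge0$ satisfies \eqref{cons} and that $\|f_0\|_{H^K_{\ell+\rho}}$ is small enough. Then \eqref{BE} has a global classical solution $F=\mu+\sqrt\mu f\ge0$. The norm $\|f(t)\|_{H^K_\ell}$ is at most $Ce^{-\lambda t}\|f_0\|_{H^K_{\ell+\rho}}$ if $\gamma+2s\ge0$, and at most $C(1+t)^{-\rho}\|f_0\|_{H^K_{\ell+\rho}}$ otherwise.
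\end{theorem}

A parallel theory in the whole space is due to Alexandre-Morimoto-Ukai-Xu-Yang \cite{AMUXY2}. The spatial regularity was later lowered to $B^{3/2}_{2,1}$ by Morimoto-Sakamoto \cite{MS}, and to the Wiener algebra by Duan-Liu-Sakamoto-Strain \cite{DLSS}. Global existence for small perturbations in weighted $L^\infty$ was shown by Alonso-Morimoto-Sun-Yang \cite{AMSY}, Silvestre-Snelson \cite{SS} and Henderson-Snelson-Tarfulea \cite{HST}. The last two works use the regularity theory of Imbert-Silvestre \cite{IS}. With angular cut-off, bounded data of large amplitude and small relative entropy were treated by Duan-Huang-Wang-Yang \cite{DHWY}.

Three works are closest to ours.
\begin{itemize}
\item For $n=3$ and $\gamma<0$, \cite{HST} constructs local solutions from large bounded data, allowing polynomial tails and vacuum. Uniqueness is proved there for H\"older continuous data satisfying \eqref{V}. Uniqueness without regularity is posed as an open question.
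\item For moderately soft potentials, Deng-Sakamoto \cite{DS} prove uniqueness when one of the two solutions has a Gaussian lower bound and logarithmic regularity in $L^\infty_x$. See \cite{AGS,Wang} for related results on the Landau equation.
\item For $x\in\R^n$, $n\ge3$ and $-n-2s<\gamma\le-2s$, Chen-Nguyen-Yang \cite{CNY} prove global well-posedness when a Riesz potential in $v$ of a local supremum in $x$ of the perturbation is small. They allow polynomial tails, and stronger singularities in $v$ than we do.
\end{itemize}
All of these constructions of solutions require an $L^\infty_x$ bound on the data. The uniqueness results require, in addition, either some continuity or smallness. Theorem \ref{local} requires none of these.

\subsection{Reformulation}
We use a decreasing Gaussian weight, as in \cite{AMUXY1}. Fix $a_0>0$, and for $0\le t\le a_0/2$ write
$$
F=MG,\qquad M=e^{-(a_0-t)\ang v^2},\qquad\Lambda(t)=\max\{1,\|G(t)\|_\infty\}.
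$$
Then \eqref{BE} becomes
\begin{equation}\label{Geq}
YG+\ang v^2G=\Gamma_M(G,G),\qquad\Gamma_M(g,h)=\int dv_*d\sigma\,BM_*(g'_*h'-g_*h).
\end{equation}
The operator $\Gamma_M$ makes sense for any Schwartz function $M$. We write $\Gamma$ for it when $M$ is the Gaussian above. By the pre-post collisional change of variables,
\begin{equation}\label{weak}
(\Gamma_M(g,h),f)=\int dx\,dv\,dv_*d\sigma\,B\,g_*h\,(M'_*f'-M_*f).
\end{equation}
Implicit constants may depend on the kernel, on the weights and exponents involved, and on $A$, $\delta$ and (locally uniformly) $a_0$. They never depend on the length of a time interval.

\subsection{Main estimates}\label{sec:main}
Put
$$
\kappa=\tfrac14\min\{s,n+\gamma\},\qquad\nu=\frac2{2-(\gamma+2s)_+},\qquad s'=\frac s{1+2s}.
$$
The first estimate is crude in its weights. Its useful feature is that part of $g$ is measured in a norm of negative order.

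\begin{lemma}[Non-linear estimate]\label{tri}
There is an $m_0\ge n+2$, depending only on $n,s,\gamma$, with the following property. If $m_1+m_2\ge m_0$, $\frac1{q_1}+\frac1{q_2}+\frac1{q_3}=1$ and $q_2,q_3\ge2$, then
$$
|(\Gamma_M(g,h),f)|\lesssim\|Jg\|_{q_1}^\kappa\|g\|_{q_1}^{1-\kappa}\|Dh\|_{q_2,m_1}\|Df\|_{q_3,m_2}.
$$
The constant is uniform for $M$ in a bounded set of Schwartz functions.
\end{lemma}

\begin{lemma}[Coercive inequality]\label{coer}
Let $0\le G\le\Lambda$ with $\Lambda\ge1$, and let $\ell\ge0$, $2\le q<\infty$ and $u\in\cS$. Then
\begin{equation}\label{Lq}
(\Gamma(G,u),\ang v^{q\ell}|u|^{q-2}u)\le\tfrac12\|u\|^q_{q,\ell+2/q}+C\Lambda^\nu\|u\|^q_{q,\ell}.
\end{equation}
If $q=2$ and $G$ satisfies \eqref{V}, then $c\|Du\|^2_{2,\ell-m_0}$ may be added to the left side, where $c>0$ does not depend on $\Lambda$.
\end{lemma}

For a time interval $I$ we define
$$
\|u\|_{X(I)}=\sup_I\|u\|_2+\|u\|_{L^2(I;H^s_v)}+\|Yu\|_{L^2(I;H^{-s}_v)+L^1(I;L^2)}.
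$$

\begin{lemma}[Averaging]\label{avg}
If $\ang vu\in L^2(I;L^2)$, then
$$
\big\||\nabla_x|^{1/2}Ju\big\|_{L^2(I;L^2)}+\big\||\nabla_x|^{s'}u\big\|_{L^2(I;L^2)}\lesssim\|u\|_{X(I)}.
$$
\end{lemma}

We now fix, for the rest of the paper,
$$
N_1=3n+5,\qquad\bar m=\frac{2m_0}{1-s},\qquad m=N_1\bar m,\qquad\ep_*=\frac{\kappa s}{48},\qquad\ep_N=\frac\kappa{32N}.
$$

\begin{proposition}[Smoothing]\label{smooth}
There is an $N_0\ge N_1$ such that for every integer $N\ge N_0$ there are $p_N\in[4,\infty)$ and $\ell_N\ge0$ with the following property. Given $A$ and $\delta$, there is a $T_0>0$ as follows. Let $G\in C^\infty([0,T_1];\cS)$, with $T_1\le T_0$, be a nonnegative solution of \eqref{Geq}. Suppose that $\|G(0)\|_{p_N,\ell_N}\le A$ and that $F(0)$ satisfies \eqref{V}. Then for $0<t\le T_1$ the function $F(t)$ satisfies $(V_{\delta/4})$, and
\begin{gather}
\|G(t)\|_\infty\le t^{-\ep_N},\qquad\|DG(t)\|_{\infty,m+3Nm_0}\le t^{-1/2-\ep_*},\label{boot}\\
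\sum_{|\alpha|\le N}\|\partial_{x,v}^\alpha G(t)\|_{2,m}\le Ct^{-C}.\label{high}
\end{gather}
\end{proposition}

The exponents in our theorems are $p=p_{N_0}$ and $\ep_0=\ep_{N_0}$. We take $N_0$ so large that $\ep_0\le\ep_*/2$ and $\nu\ep_0\le1/2$.

\subsection{Outline of the article, and overview of the proof}
Here is the heuristic picture. At time $t$, the diffusion has smoothed the solution at scale $t^{1/2s}$ in $v$, so that at best $DG\approx t^{-1/2}$. The equation for a difference $W$ of two solutions contains $\Gamma(W,G)$, and this term just fails to be controlled, because $\int_0dt/t=\infty$. However, $\Gamma(W,G)$ depends on $W$ essentially through velocity averages. On a time interval of length $t$, these are smaller than $W$ by a \emph{power} of $t$. So the problem with bounded data is subcritical.

The same gain appears when we differentiate the equation. It yields \eqref{boot} by energy estimates alone, with no De Giorgi or Schauder theory. All constants are then polynomial in $\|G\|_\infty$, and this leaves room for unbounded data.

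Norms of negative order and hypoelliptic gains were used for uniqueness in \cite{AGS,DS}. Lemma \ref{avg} is a version of the theorems of \cite{GLPS,Bou}, proved with the multiplier method of \cite{JLT,AL}. The use of Bobylev's identity to gain derivatives goes back to \cite{BD}.

Sections \ref{sec:tri} and \ref{sec:coer} prove Lemmas \ref{tri} and \ref{coer}. Section \ref{sec:smooth} proves Lemma \ref{avg} and Proposition \ref{smooth}. Uniqueness is shown in Section \ref{sec:uniq}, and the theorems are completed in Section \ref{sec:ex}.

\section{Physical decomposition and upper bounds for the trilinear form}\label{sec:tri}

Singular integrals are understood as limits of the integrals with kernels
$$
B^\ep=B\,\ind_{\theta\ge\ep}\,\chi(\ep(v-v_*)),\qquad0<\ep\le1/2.
$$
The proofs of Lemma \ref{tri}, of \eqref{Lq} and of \eqref{point} below apply to $B^\ep$, uniformly in $\ep$. We argue with smooth functions, and extend the estimates by density.

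\subsection{The collisional geometry}
Put $y=v'-v$ and $w=v'_*-v$. Then $v_*=v+y+w$, $y\perp w$ and $|y|\le|w|$. Together with the conservation of energy, this gives
\begin{equation}\label{geom}
\ang{v'}+\ang{v_*}\lesssim\ang v\ang{v'_*},\qquad\ang v\lesssim\ang{v'}\ang{v'_*}.
\end{equation}
For fixed $v$, the Carleman representation (see \cite{Sil}) reads
\begin{equation}\label{carl}
B\,d\sigma\,dv_*=\mathcal B(|y|,|w|)\,dy\,dw,\qquad\mathcal B\approx\frac{|w|^{\gamma+2s}}{|y|^{n-1+2s}}\ind_{|y|\le|w|},
\end{equation}
where $w\in\R^n$ and $y\in w^\perp$. If we integrate instead over $y\in\R^n$ and $w\in y^\perp$, the density is multiplied by $|w|/|y|$. By the pre-post collisional symmetry, the same formulas hold with $v'$ fixed; then $v_*=v'+w$, $v=v'-y$ and $v'_*=v_*-y$.

The cancellation lemma of \cite{ADVW} states that
\begin{equation}\label{cancel}
\int dv\,d\sigma\,B(\phi'-\phi)=C_b\int dv\,|v-v_*|^\gamma\phi(v),
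\end{equation}
and likewise with $v$ and $v_*$ interchanged. For $B^\ep$, the function $C_b|v-v_*|^\gamma$ is replaced by one which is $O(|v-v_*|^\gamma)$. Writing $F'_*\phi'-F_*\phi=F'_*(\phi'-\phi)+\phi(F'_*-F_*)$, and using the symmetry of \eqref{carl} under $y\mapsto-y$, we get
\begin{equation}\label{point}
|Q(F,\phi)(v)|\lesssim|\phi|_{C^2}\int dw\,|F(v+w)|\,(|w|^{\gamma+2s}+|w|^\gamma).
\end{equation}

\subsection{Smooth kinetic factors}
Define
\begin{gather*}
[g]=\sup_\zeta\ang\zeta^{-2\kappa}|\hat g(\zeta)|,\qquad\{\Phi\}=\int d\zeta\,\ang\zeta^3|\hat\Phi(\zeta)|,\\
\cT_{\Phi,M}(g,h,f)=\int dv\,dv_*d\sigma\,b\,\Phi(v-v_*)\,g_*h\,(M'_*f'-M_*f).
\end{gather*}

\begin{proposition}\label{max}
If $g$ and $h$ are supported in $B_R$, with $R\ge1$, then
$$
|\cT_{\Phi,M}(g,h,f)|\lesssim R^{n+2}\{\Phi\}\{M\}\,[g]\,|h|_{H^s}|f|_{H^s}.
$$
\end{proposition}

\begin{proof}
First let $\Phi=M=1$. Put $\xi^\pm=(\xi\pm|\xi|\sigma)/2$ and $\Psi_\xi(\zeta)=\hat g(\zeta)\hat h(\xi-\zeta)$. Bobylev's identity (see \cite{ADVW}) gives
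$$
\cT_{1,1}=c_n\int d\xi\,d\sigma\,b\Big(\frac\xi{|\xi|}\cdot\sigma\Big)\big[\Psi_\xi(\xi^-)-\Psi_\xi(0)\big]\hat f(-\xi).
$$
Here $|\xi^-|=|\xi|\sin(\theta/2)$, where $\theta$ is now the angle between $\xi$ and $\sigma$.

Consider the region $|\xi^-|\ge1$. Since $2\kappa<2s$, we have $\int_{|\xi^-|\ge1}d\sigma\,b\,|\xi^-|^{2\kappa}\lesssim|\xi|^{2s}$. Bound $\hat g$ by $[g]$ and apply Cauchy-Schwarz. In the factor containing $\hat h(\xi^+)$, change variables from $\xi$ to $\xi^+$ at fixed $\sigma$. This halves the angle, while the Jacobian and $|\xi^+|/|\xi|$ are comparable to one. Hence this region contributes $O([g]|h|_{H^s}|f|_{H^s})$.

In the region $|\xi^-|\le1$ we expand $\Psi_\xi$ to second order. By symmetry,
$$
\int_{|\xi^-|\le1}d\sigma\,b\,\xi^-=\frac\xi{|\xi|^2}\int_{|\xi^-|\le1}d\sigma\,b\,|\xi^-|^2,\qquad\int_{|\xi^-|\le1}d\sigma\,b\,|\xi^-|^2\lesssim\min\{|\xi|^2,|\xi|^{2s}\}.
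$$
So the $\sigma$ integral is $O(\ang\xi^{2s}|\Psi_\xi|_{C^2(B_1)})$. Since $g=g\chi(\cdot/R)$ and $h=h\chi(\cdot/R)$,
$$
|\Psi_\xi|_{C^2(B_1)}\lesssim R^{n+2}[g]\int d\xi'\,\ang{\xi-\xi'}^{-n-2}|\hat h(\xi')|.
$$
Young's inequality completes this case.

In general let $e_\zeta(v)=e^{i\zeta\cdot v}$. Because $v'_*=v+v_*-v'$,
$$
\cT_{\Phi,M}(g,h,f)=c_n'\int d\zeta_1d\zeta_2\,\hat\Phi(\zeta_1)\hat M(\zeta_2)\,\cT_{1,1}(e_{\zeta_2-\zeta_1}g,e_{\zeta_2+\zeta_1}h,e_{-\zeta_2}f).
$$
The modulations increase the product of the three norms by a factor of at most $C\ang{\zeta_1}^3\ang{\zeta_2}^3$.
\end{proof}

\subsection{The main non-linear estimate}
\begin{proof}[Proof of Lemma \ref{tri}]
We work at a fixed $x$; H\"older's inequality in $x$ is applied at the end. Let $\psi$ be a smooth cut-off adapted to a ball $O$ of radius $\lambda$. We may estimate $\int dv\,g\psi e_{-\zeta/\lambda}$ directly, or after writing $g=(I-\Delta)Jg$. The geometric mean of the two bounds is
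\begin{equation}\label{gain}
\Big|\int dv\,g\psi e_{-\zeta/\lambda}\Big|\lesssim\ang{\zeta/\lambda}^{2\kappa}(1+\lambda^{-1})^{2\kappa\,\ind_{|\zeta|\le1}}\Big(\int_O|Jg|\Big)^\kappa\Big(\int_O|g|\Big)^{1-\kappa}.
\end{equation}
For $\lambda\le1$ the prefactor may be replaced by $\lambda^{-2\kappa}\ang\zeta^{2\kappa}$, since in that case $|(I-\Delta)(\psi e_{-\zeta/\lambda})|\lesssim\lambda^{-2}\ang\zeta^2$.

Suppose first that $h$, $f$ and $M$ are supported in $B_R$. We claim that
\begin{equation}\label{loc}
\Big|\int dv\,\Gamma_M(g,h)f\Big|\lesssim R^C\{M\}\,|Jg|_{q_1}^\kappa|g|_{q_1}^{1-\kappa}|Dh|_{q_2}|Df|_{q_3}.
\end{equation}
Decompose the kinetic factor as
$$
|z|^\gamma=|z|^\gamma(1-\chi(z))+\sum_{\lambda=1,\frac12,\frac14,\dots}\lambda^\gamma\Phi_0(z/\lambda),\qquad\Phi_0=|z|^\gamma(\chi(z)-\chi(2z)).
$$
Only $|v_*|\lesssim R$ contributes to \eqref{weak}. For the first piece we may therefore cut off both $g$ and the kinetic factor at radius $CR$. Proposition \ref{max}, \eqref{gain} and H\"older's inequality then give \eqref{loc}.

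For the piece at scale $\lambda$, split $h$ with a partition of unity subordinate to boundedly overlapping balls of radius comparable to $\lambda$. Since $|v-v_*|\le2\lambda$ and $|v-v'|\le2\lambda$, we may cut off $g$ and $f$ inside a fixed dilate $O$ of each ball. Rescale $O$ to unit size. This produces the factor $\lambda^{2n+\gamma}$ and does not increase $\{M\}$. Let $\langle\cdot\rangle_O$ denote the average over $O$. The $H^s$ norm of the rescaled piece of $h$ is $O(\langle|Dh|^2\rangle_O^{1/2})$, and similarly for $f$. By Proposition \ref{max} and \eqref{gain}, this piece is bounded by a constant times
$$
\lambda^{n+\gamma-2\kappa}\{M\}\sum_O\lambda^n\langle|Jg|\rangle_O^\kappa\langle|g|\rangle_O^{1-\kappa}\langle|Dh|^2\rangle_O^{1/2}\langle|Df|^2\rangle_O^{1/2}.
$$
Jensen's and H\"older's inequalities bound the sum over $O$ by the product of norms in \eqref{loc}. The sum over $\lambda$ converges because $2\kappa<n+\gamma$. This proves \eqref{loc}.

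In general, write $h=\sum h_c$ and $M=\sum M_d$, using a partition of unity at unit scale with centers $c,d\in\mathbb Z^n$. For the pair $(c,d)$, \eqref{geom} allows us to cut off $f$ to the region
$$
\ang c/\ang d\lesssim\ang v\lesssim\ang c\ang d.
$$
We apply \eqref{loc} with $R\approx\ang c\ang d$. For any $L$, this term is at most a constant times
$$
\ang c^{C-m_1-m_2}\ang d^{C+|m_2|-L}\,|Jg|_{q_1}^\kappa|g|_{q_1}^{1-\kappa}|Dh|_{q_2,m_1}|Df|_{q_3,m_2}.
$$
This is summable if $m_1+m_2\ge m_0:=C+n+2$.
\end{proof}

\section{The coercive estimates}\label{sec:coer}

\subsection{Cancellations and coercivity}
\begin{proof}[Proof of Lemma \ref{coer}]
Let $U=\ang v^\ell u$ and $\Theta=M'_*\ang{v'}^\ell\ang v^{-\ell}$. In \eqref{weak} we use Young's inequality in the form $|U||U'|^{q-1}\le\frac1q|U|^q+\frac{q-1}q|U'|^q$. The left side of \eqref{Lq} is then at most $\frac1qI_1+\frac{q-1}q(I_2+I_3)$, where
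\begin{gather*}
I_1=\int BG_*|U|^q(\Theta-M_*),\qquad I_2=\int BG_*|U'|^q(\Theta-M_*),\\
I_3=\int BG_*M_*(|U'|^q-|U|^q).
\end{gather*}
If $q=2$, we keep in addition the term $-\frac12\mathcal D$, where
$$
\mathcal D=\int BG_*\Theta(U'-U)^2.
$$
We claim that each $I_i$ is $O(\Lambda\int\ang v^{\gamma+2s}|U|^q)$. For $I_3$ this follows from \eqref{cancel}. Below, $L$ is arbitrarily large and $z=v-v_*$.

Where $|y|\ge1$, \eqref{geom} gives $|\Theta-M_*|\lesssim\ang{v_*}^{-L}+\ang{v'_*}^{-L}$. This bound is invariant under the pre-post collisional change of variables, so it is enough to treat $I_1$. For the first summand use $\int_{|y|\ge1}d\sigma\,b\lesssim|z|^{2s}$, and for the second use \eqref{carl}. Both give the weight $\ang v^{\gamma+2s}$.

Where $|y|\le1$, we regard $\Theta$ as a function of $y$. We keep $(v,v_*)$ fixed in $I_1$, and $(v',v_*)$ fixed in $I_2$. In both cases $\Theta=M_*$ at $y=0$, and the first two derivatives are $O(\ang{v_*}^{-L})$. In $I_1$ we have
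$$
\int_{|y|\le1}d\sigma\,b\,y=-\frac z{|z|^2}\int_{|y|\le1}d\sigma\,b\,|y|^2,\qquad\int_{|y|\le1}d\sigma\,b\,|y|^2\lesssim\min\{|z|^2,|z|^{2s}\}.
$$
We are left with $\int dv_*\ang{v_*}^{-L}|z|^\gamma\ang z^{2s}\lesssim\ang v^{\gamma+2s}$. In $I_2$, the linear term vanishes by the symmetry of \eqref{carl}. The remainder gives $\int dw\,\ang{v'+w}^{-L}|w|^{\gamma+2s}\lesssim\ang{v'}^{\gamma+2s}$. This proves the claim. Since $C\Lambda\ang v^{\gamma+2s}\le\frac12\ang v^2+C'\Lambda^\nu$, \eqref{Lq} follows.

Now assume \eqref{V}. Fix $x$, so that $G\ge\delta$ on $B_\delta(v_0)$. In $\mathcal D$ keep only the collisions with $v_*\in B_\delta(v_0)$ and $|y|\le\delta/8$. For these, $G_*\Theta\gtrsim1$. Use \eqref{carl} with $v'$ fixed and $w\in y^\perp$. If $|(v'-v_0)\cdot y|\le\delta|y|/2$, the set of $w\in y^\perp$ with $v'+w\in B_\delta(v_0)$ and $|w|\ge\delta/8$ has measure $\gtrsim1$. On this set $|w|^{\gamma+2s+1}\gtrsim\ang{v'}^{-n}$. After renaming the variables, we have at this $x$
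\begin{equation}\label{cone}
\mathcal D\gtrsim\int dv\int_{|y|\le\delta/8}dy\,\ang v^{-n}\frac{|U(v+y)-U(v)|^2}{|y|^{n+2s}}\ind_{|(v-v_0)\cdot y|\le\delta|y|/2}.
\end{equation}
Take a lattice partition of unity $\{\chi_j\}$ with $\chi_j$ supported in $B_{\delta/4}(v_j)$. The set
$$
\Omega_j=\{\omega\in\mathbb S^{n-1}:|(v_j-v_0)\cdot\omega|\le\delta/4\}
$$
has measure $\gtrsim\ang{v_j}^{-1}$. Hence $\int_{\Omega_j}d\omega\,|e\cdot\omega|^2\gtrsim|\Omega_j|^3\gtrsim\ang{v_j}^{-3}$ for every unit vector $e$. For $|\eta|\ge1$, restricting to $r\le\delta/(8|\eta|)$ then shows that
$$
\int_{\Omega_j}d\omega\int_0^{\delta/8}dr\,\frac{1-\cos(r\omega\cdot\eta)}{r^{1+2s}}\gtrsim\ang{v_j}^{-3}|\eta|^{2s}.
$$
Apply Plancherel's theorem to $\chi_jU$, multiply by $\ang{v_j}^{-n}$, and sum over $j$. The commutators with $\chi_j$ contribute $O(|U|_2^2)$. By \eqref{cone},
$$
\sum_j\ang{v_j}^{-n-3}|\chi_jU|^2_{H^s}\lesssim\mathcal D+|U|_2^2.
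$$
The left side controls $|Du|^2_{2,\ell-m_0}$. We finish by integrating in $x$.
\end{proof}

\subsection{The energy inequality}
We define
\begin{gather*}
\cE_I(u)^2=\sup_I\|u\|^2_{2,m}+\int_Idt\,\big(\|Du\|^2_{2,m-m_0}+\|u\|^2_{2,m+1}\big),\\
\|S\|_*=\sup\{|(S,f)|:\|Df\|_{2,-m-m_0}\le1\}.
\end{gather*}
Let $G\ge0$ satisfy \eqref{V} on $I=[t_1,t_2]$, with $\int_I\Lambda^\nu\lesssim1$. Suppose that
$$
Yu+\ang v^2u=\Gamma(G,u)+S_1+S_2.
$$
Lemma \ref{coer} and Gr\"onwall's inequality give
\begin{equation}\label{energy}
\cE_I(u)\lesssim\|u(t_1)\|_{2,m}+\|S_1\|_{L^2(I;*)}+\int_Idt\,\|S_2\|_{2,m}.
\end{equation}
Since $m\ge2m_0$, Lemma \ref{tri} gives
\begin{equation}\label{crude}
\|\Gamma(G,u)\|_{H^{-s}_v}\lesssim\Lambda\|Du\|_{2,m-m_0},\qquad\|S\|_{H^{-s}_v}\lesssim\|S\|_*.
\end{equation}
These computations also apply to solutions in the class \eqref{class}, provided that $a_0<c$. Indeed, away from $t=0$ we then have $G\in L^2_tH^s_v$ and, by Lemma \ref{tri}, $YG\in L^2_tH^{-s}_v$, with every polynomial weight. For such functions $u$, the usual formulas for $\frac d{dt}\|u\|_2^2$ and $\frac d{dt}\|u_+\|_2^2$ hold. To see this, mollify in $x$, which commutes with $Y$, and use the standard parabolic chain rule.

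\subsection{Propagation of the lower bound}
The following barrier argument is of the kind used in \cite{HST}.

\begin{lemma}\label{lower}
Let $F=MG$ be a solution, with $a_0<c$, whose initial datum satisfies \eqref{V}. Then $F(t)$, and hence $G(t)$, satisfies $(V_{\delta/4})$ as long as $\int_0^t\Lambda$ is smaller than a constant $c_\delta>0$.
\end{lemma}

\begin{proof}
Given $x_0$ and the corresponding $v_0$, let
$$
\psi=\delta\,\chi\Big(\frac{2(x-tv-x_0)}\delta\Big)\chi\Big(\frac{2(v-v_0)}\delta\Big),\qquad\phi=\psi-\beta(t)\chi(\delta v/2),
$$
where $\beta=C_1\int_0^t\Lambda$. By \eqref{point}, we can choose $C_1$ so that $Y\phi\le Q(F,\phi)$ on the support of $\psi$, as long as $t\le1$ and $\beta\le1$.

Let $V=\phi-F$. Then $V_+(0)=0$, and $V_+$ is supported in the support of $\psi$. Since $V(V_+'-V_+)\le\frac12(V_+'^2-V_+^2)$, \eqref{cancel} gives
$$
\frac12\frac d{dt}\|V_+\|_2^2\le(Q(F,V),V_+)\lesssim\Lambda\|V_+\|_2^2.
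$$
So $F\ge\phi$. If $t\le\delta^2/8$ and $\beta\le\delta/2$, then $\phi\ge\delta/2$ on $B_{\delta/4}(x_0)\times B_{\delta/4}(v_0)$.
\end{proof}

\section{Space-time estimates and smoothing}\label{sec:smooth}

\subsection{Velocity averaging}
\begin{proof}[Proof of Lemma \ref{avg}]
We have $\partial_t\hat u-k\cdot\nabla_\eta\hat u=\widehat{Yu}$. For a bounded real symbol $\phi(k,\eta)$, therefore,
\begin{equation}\label{mult}
\frac d{dt}\sum_k\int d\eta\,\phi|\hat u|^2+\sum_k\int d\eta\,(k\cdot\nabla_\eta\phi)|\hat u|^2=2\operatorname{Re}\sum_k\int d\eta\,\phi\,\widehat{Yu}\,\bar{\hat u}.
\end{equation}
For $k\ne0$ choose $\phi=\arctan\frac{k\cdot\eta}{|k|\lambda}$, with $\lambda=\lambda(k)\ge1$. Integration in time gives
$$
\int_Idt\sum_k\int d\eta\,\frac{|k|}\lambda\ang{\eta/\lambda}^{-2}|\hat u|^2\lesssim\|u\|^2_{X(I)}.
$$
The choice $\lambda=1$ proves the first bound. The choice $\lambda=|k|^{1/(1+2s)}$ proves the second bound in the region $|\eta|\le\lambda$. In the remaining region we have $|k|^{s'}\le|\eta|^s$.
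\end{proof}

For $0<T\le1$ we will use the scales
$$
I=[T/2,T],\qquad\tau=T^{1/2s}\le T^{1/2},\qquad k_*=T^{1/4}/(\tau T).
$$
Since $k_*^{-1/2}\le T^{5/8}$, Lemma \ref{avg} implies
\begin{equation}\label{hi}
\|\ind_{|k|>k_*}Ju\|_{L^2(I;L^2)}\lesssim T^{5/8}\|u\|_{X(I)}.
\end{equation}
The trivial bound would have $T^{1/2}$ in place of $T^{5/8}$.

\subsection{Interpolation inequalities}
The $2n$ vector fields
$$
Z=\big(\tau T\,\nabla_x,\ \tau(t\nabla_x+\nabla_v)\big)
$$
commute with each other and with $Y$. We write $Z^ju$ for the collection of derivatives of order $j$, and $Z^{\le j}u$ for those of order at most $j$. Let $u$ be smooth and rapidly decaying, with values in a Hilbert space, and let $r_j$ be an affine function of $j$. We have the Gagliardo-Nirenberg inequalities \cite{Nir}
\begin{align}
\|Z^ju\|_{2N/j}&\lesssim\|u\|_\infty^{1-j/N}\|Z^Nu\|_2^{j/N},\label{GN1}\\
\|Z^{\le j}u\|_{2N/j,r_j}&\lesssim\|u\|_{\infty,r_0}^{1-j/N}\|Z^{\le N}u\|_{2,r_N}^{j/N},\label{GN2}
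\end{align}
for $0\le j\le N$, uniformly in $t$ and $T$. Indeed, for $q\ge2$, integration by parts gives
$$
\int\ang v^{qr}|Z_ih|^q\lesssim\int\ang v^{qr}|h||Z_ih|^{q-2}\big(|Z_i^2h|+|r||Z_ih|\big).
$$
By H\"older's inequality, the left sides $\mathsf a_j$ of \eqref{GN1} or of \eqref{GN2} satisfy $\mathsf a_j^2\lesssim\mathsf a_{j-1}\mathsf a_{j+1}$, and this implies both inequalities. Note that $Du$ is the length of the vector $(u,\,u(\cdot+y)-u)$ in $\R\oplus L^2(B_1;|y|^{-n-2s}dy)$. So \eqref{GN2} also holds with $D$ inserted in each norm.

Let $\cZ$ be the Fourier multiplier with symbol $\ang{(\tau Tk,\tau\eta)}$. For $0\le t\le T$ we have $\|\cZ^Nu\|_2\approx\|Z^{\le N}u\|_2$. With $\vartheta=N/(N+s')$, we also have
\begin{equation}\label{GN3}
\|Z^{\le N}u\|_{2,m}\lesssim\|\cZ^{N+s'}u\|_2^\vartheta\,\|u\|_{2,(m+1)/(1-\vartheta)}^{1-\vartheta}.
\end{equation}
To prove this, take a dyadic partition of unity $\{\psi_i\}$ in $\ang v$. Apply the unweighted inequality to each $\psi_iu$, multiply by $2^{im}$, and sum. Multiplication by $\psi_i$ is uniformly bounded for the norm $\|\cZ^{N+s'}\cdot\|_2$, by interpolation between integer orders.

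\subsection{The main a priori estimate}
\begin{proof}[Proof of Proposition \ref{smooth}]
Since $G$ is smooth, \eqref{boot} holds for small $t$. We assume that it holds on $(0,T]$, where $T\le T_1$. We will prove that both inequalities are strict at $t=T$, and that \eqref{high} holds there, provided $T_0$ is small. The proposition then follows by continuity.

By assumption, $\int_0^T\Lambda^\nu\le2T^{1/2}$. So Lemma \ref{lower} gives $(V_{\delta/4})$, and \eqref{Lq} gives
\begin{equation}\label{Lp}
\|G(t)\|_{p_N,\ell_N}\lesssim1,\qquad0\le t\le T.
\end{equation}
We take
$$
\ell_N=n+\max\{(m+1)/(1-\vartheta),\ 2(m+3Nm_0)\}.
$$
By H\"older's inequality, \eqref{Lp} then bounds the last norm in \eqref{GN3} for $u=G$. From now on $\Lambda$ denotes $(T/2)^{-\ep_N}$.

\emph{Step 1: the differentiated equation.} On $I=[T/2,T]$ let $\zeta=2t/T-1$, and fix an integer $L\ge1/(1-\vartheta)$. Put
$$
u=\zeta^LZ^{\le N}G,\qquad\cE=\cE_I(u),\qquad\cR^2=\frac1T\int_Idt\,\zeta^{2L-2}\|Z^{\le N}G\|^2_{2,m}.
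$$
Then $u(T/2)=0$ and $Yu+\ang v^2u=\Gamma(G,u)+S_1+S_2$. Here $S_2$ collects the terms in which $\zeta^L$ or $\ang v^2$ is differentiated, so that $\int_I\|S_2\|_{2,m}\lesssim\cR+\tau\cE$. By the Leibniz rule, $S_1$ is a sum of terms
$$
\zeta^L\tau^{|\beta|}\,\Gamma_{\partial^\beta M}(Z^{\alpha_1}G,Z^{\alpha_2}G),\qquad|\alpha_1|+|\alpha_2|+|\beta|\le N,\quad|\alpha_1|+|\beta|\ge1.
$$
Let $\Sigma=\|S_1\|_{L^2(I;*)}$. For small $T$, \eqref{energy} and \eqref{crude} yield
\begin{equation}\label{s1}
\cE\lesssim\Sigma+\cR,\qquad\|u\|_{X(I)}\lesssim\Lambda\cE+\Sigma+\cR.
\end{equation}

\emph{Step 2: the commutator is small.} For a given term of $S_1$, set $j=\max\{|\alpha_1|,1\}$, so that $|\alpha_2|\le N-j$. Apply Lemma \ref{tri} with $q_1=2N/j$, $q_2=2N/(N-j)$, $q_3=2$ and $m_1=m+2m_0$.

For the second argument, use \eqref{GN2} with $r_i=m-m_0+3m_0(N-i)$, and then \eqref{boot}:
$$
\|DZ^{\alpha_2}G\|_{q_2,m+2m_0}\lesssim(T^{-1/2-\ep_*})^{j/N}\|DZ^{\le N}G\|_{2,m-m_0}^{1-j/N}.
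$$
If $\beta=0$, then $|\alpha_1|=j$. We apply \eqref{GN1} to $G$ and to $JG$, noting that $\|JG\|_\infty\le\Lambda$:
$$
\|JZ^{\alpha_1}G\|_{q_1}^\kappa\|Z^{\alpha_1}G\|_{q_1}^{1-\kappa}\lesssim\Lambda\big(\|JZ^NG\|_2^\kappa\|Z^NG\|_2^{1-\kappa}\big)^{j/N}.
$$
If $\beta\ne0$, we bound the same quantity by $C\Lambda\|Z^{\le N}G\|_2^{j/N}$ using \eqref{GN2}, and we keep a factor $\tau$.

Each resulting product is homogeneous of degree one in the top order norms, so the factor $\zeta^L$ can be distributed among them. Define
$$
\mathcal J=T^{-1/2}\|\zeta^LJZ^NG\|_{L^2(I;L^2)}.
$$
Since $\|u\|_{L^2(I;L^2)}\le T^{1/2}\cE$, H\"older's inequality in time gives
\begin{equation}\label{s2}
\Sigma\lesssim\Lambda\sum_{j=1}^N\big(T^{-\ep_*}\mathcal J^\kappa\cE^{1-\kappa}\big)^{j/N}\cE^{1-j/N}+\tau\Lambda T^{-\ep_*}\cE.
\end{equation}
We first insert the trivial bound $\mathcal J\lesssim\cE$. As $\ep_N\le\ep_*$, we learn from \eqref{s1} that $\|u\|_{X(I)}\lesssim T^{-2\ep_*}(\cE+\cR)$.

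Next we improve the bound on $\mathcal J$. For $|k|\le k_*$ we have $\ang\eta^{-2}(\tau T|k|+\tau|\eta|)\le2T^{1/4}$. So these frequencies contribute $O(T^{1/4}\cE)$ to $\mathcal J$. For the others we use \eqref{hi}. Thus
$$
\mathcal J\lesssim T^{1/8-2\ep_*}(\cE+\cR).
$$
Since $\kappa/8-3\ep_*\ge\kappa/16=2N\ep_N$, \eqref{s2} now gives $\Sigma\lesssim T^{\ep_N}(\cE+\cR)$. For small $T_0$, \eqref{s1} becomes
\begin{equation}\label{s3}
\cE\lesssim\cR,\qquad\|u\|_{X(I)}\lesssim\Lambda\cR.
\end{equation}

\emph{Step 3: the time cut-off.} Because $(\tau T)^{s'}=\tau^s=T^{1/2}$, the symbol of $\cZ^{s'}$ is $O(1+T^{1/2}|k|^{s'}+T^{1/2}|\eta|^s)$. By Lemma \ref{avg},
$$
T^{-1/2}\|\zeta^L\cZ^{N+s'}G\|_{L^2(I;L^2)}\lesssim\|u\|_{X(I)}.
$$
Now use \eqref{GN3}, the inequality $\zeta^{L-1}\le\zeta^{L\vartheta}$, and \eqref{s3}. We obtain $\cR\lesssim(\Lambda\cR)^\vartheta$, that is, $\cR\lesssim\Lambda^{N/s'}$. Since $N\ep_N/s'\le1/2$, we conclude that
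\begin{equation}\label{s4}
\|Z^{\le N}G(T)\|_{2,m}\lesssim T^{-1/2}.
\end{equation}
This implies \eqref{high}.

\emph{Step 4: pointwise bounds.} Fix $(x_1,v_1)$, and consider
$$
\tilde G(x,v)=G(T,x_1+\tau Tx,v_1+\tau v)
$$
on the unit ball of $\R^{2n}$. This change of variables has Jacobian $T^d$, where $d=n+n/s$. By \eqref{Lp} and \eqref{s4},
$$
\|\tilde G\|_{L^{p_N}}\lesssim T^{-d/p_N}\ang{v_1}^{-\ell_N},\qquad\|\tilde G\|_{H^N}\lesssim T^{-(d+1)/2}.
$$
In the Gagliardo-Nirenberg inequality for $\|\tilde G\|_{L^\infty}$, the exponent of the $H^N$ norm is at most $2n/p_N$. Hence
$$
\|G(T)\|_\infty\lesssim T^{-(n+1)(d+1)/p_N}.
$$
Next use $H^{n+2}\subset C^1$, and interpolate between $L^2$ and $H^N$. Since $N\ge2(n+2)$,
$$
\|\tilde G\|_{C^1}\lesssim\ang{v_1}^{-\ell_N/2}\,T^{-d/p_N-(n+2)(d+1)/(2N)}.
$$
Choose $N_0$ so that also $(n+2)(d+1)/(2N_0)\le\ep_*/4$. Then choose $p_N$ so that $(n+1)(d+1)/p_N\le\ep_N/2$. Splitting the integral which defines $D$ at $|y|=\tau$, we see that $DG(v)\lesssim\tau^{-s}\sup_{B_1(v)}(|G|+\tau|\nabla_vG|)$. Therefore
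$$
\|G(T)\|_\infty\lesssim T^{-\ep_N/2},\qquad\|DG(T)\|_{\infty,m+3Nm_0}\lesssim T^{-1/2-\ep_*/2}.
$$
For small $T_0$ these bounds are strictly better than \eqref{boot}.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

\begin{proposition}\label{uniq}
Let $F_1=MG_1$ and $F_2=MG_2$ be solutions with the same initial datum, which satisfies \eqref{V}. Take $a_0$ smaller than the constant $c$ in \eqref{class} for both of them. If $\|DG_2(t)\|_{\infty,m+2m_0}\lesssim t^{-1/2-\ep_*}$, then $F_1=F_2$ on some interval $[0,T_1]$ with $T_1>0$.
\end{proposition}

\begin{proof}
Constants may now depend on the two solutions. Both $G_i$ are $O(t^{-\ep_0})$ in $L^\infty$. By Lemma \ref{lower}, both satisfy $(V_{\delta/4})$ on $[0,T_1]$ if $T_1$ is small. Apply \eqref{energy} on $[t_1,T_1]$ and let $t_1\to0$. This shows that $\cE_{[0,T_1]}(G_i)<\infty$.

The difference $W=G_1-G_2$ solves
$$
YW+\ang v^2W=\Gamma(G_1,W)+\Gamma(W,G_2),\qquad W(0)=0.
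$$
Let $\cE=\cE_{[0,T_1]}(W)$, which is finite. By \eqref{energy} and Lemma \ref{tri},
\begin{gather}
\cE^2\lesssim\int_0^{T_1}dt\,\|\Gamma(W,G_2)\|_*^2,\label{u1}\\
\|\Gamma(W,G_2)\|_*\lesssim t^{-1/2-\ep_*}\|JW\|_2^\kappa\,\cE^{1-\kappa}.\label{u2}
\end{gather}
From \eqref{u2} and \eqref{crude} we get
$$
\|YW\|_{H^{-s}_v}\lesssim t^{-\ep_*}\|DW\|_{2,m-m_0}+t^{-1/2-\ep_*}\cE.
$$
For $T\le T_1$ and $I=[T/2,T]$, it follows that
$$
\|W\|_{X(I)}\lesssim T^{-\ep_*}\cE,\qquad\int_0^Tdt\,\|YW\|_{H^{-s}_v}\lesssim T^{1/2-\ep_*}\cE.
$$

We estimate $JW$ on $I$. By \eqref{hi}, the frequencies $|k|>k_*$ contribute at most $CT^{5/8-\ep_*}\cE$ to its norm in $L^2(I;L^2)$. For the others we use $W(0)=0$, which gives
$$
\hat W(t,k,\eta)=\int_0^tdt'\,\widehat{YW}(t',k,\eta+(t-t')k).
$$
If $|k|\le k_*$, then $\ang\eta^{-2}\lesssim(Tk_*)^s\ang{\eta+(t-t')k}^{-s}$, and $(Tk_*)^s=T^{s/4-1/2}$. Hence
$$
\|\ind_{|k|\le k_*}JW(t)\|_2\lesssim T^{s/4-\ep_*}\cE,\qquad t\le T.
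$$
Altogether $\|JW\|_{L^2(I;L^2)}\lesssim T^{1/2+s/8-\ep_*}\cE$. Inserting this in \eqref{u2} gives
$$
\|\Gamma(W,G_2)\|_{L^2(I;*)}\lesssim T^{\kappa s/8-2\ep_*}\cE=T^{4\ep_*}\cE.
$$
We sum the squares over $T=2^{-j}T_1$. Then \eqref{u1} becomes $\cE^2\lesssim T_1^{8\ep_*}\cE^2$. So $\cE=0$ if $T_1$ is small.
\end{proof}

\section{Local existence, global existence and rapid decay}\label{sec:ex}

\subsection{Smooth data}
The next lemma is of a standard type. We include the proof in order to cover our whole range of parameters.

\begin{lemma}\label{reg}
Let $G_0\in\cS$ be nonnegative and satisfy \eqref{V}. Then \eqref{Geq} has a nonnegative solution in $C^\infty([0,T];\cS)$ with datum $G_0$. The time $T>0$ depends only on $a_0$, $\delta$ and $\sum_{|\alpha|\le N_1}\|\partial^\alpha G_0\|_{2,m}$.
\end{lemma}

\begin{proof}
Let $\Gamma^\ep$ be the operator with kernel $B^\ep$, and consider
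$$
YG+\ang v^2G-\ep^{2-2s}\Delta_vG=\Gamma^\ep(G,G).
$$
The operator $\Gamma^\ep$ is bounded and bilinear on polynomially weighted $L^\infty$ spaces, and it obeys the Leibniz rule. The semigroup of the left side preserves positivity. So Picard iteration gives a Schwartz solution, which persists as long as $\|G\|_\infty$ stays finite. It is nonnegative, as one sees by adding a large multiple of $G$ to both sides before iterating.

Lemma \ref{coer} remains true, uniformly in $\ep$, once the viscous term is included. Indeed, the collisions used in \eqref{cone} which $B^\ep$ discards all have $|y|\lesssim\ep\ang v$. Since $n\ge2$, they contribute $O(\ep^{2-2s}\|\nabla_vU\|_2^2)$ to the right side of \eqref{cone}.

For $N\ge N_1$ and $\ell\ge0$ put
$$
\cF_{N,\ell}=\sum_{|\alpha|\le N}\|\partial^\alpha G\|^2_{2,\ell_\alpha},\qquad\ell_\alpha=\ell+\bar m(N-|\alpha|).
$$
In the energy estimate for $\partial^\alpha G$, the commutators with $Y$ and $\ang v^2$ contribute $O(\cF_{N,\ell})$. The remaining error terms are $\Gamma^\ep_{\partial^\beta M}(\partial^{\alpha_1}G,\partial^{\alpha_2}G)$ with $|\alpha_2|<|\alpha|$. We apply Lemma \ref{tri} with $m_1=\ell_\alpha+2m_0$, and absorb the third factor in the dissipation. There are two cases.

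If $|\alpha_1|\le N-n-2$, we put the first argument in $L^\infty$ by the embedding $H^{n+1}\subset L^\infty$. For the second argument we use
$$
\|Dh\|_{2,\ell_\alpha+2m_0}\lesssim\|\nabla_vh\|_{2,\ell_\alpha}+\|h\|_{2,\ell_\alpha+\bar m},
$$
which follows by splitting the integral in $D$ at $|y|=\ang v^{-\bar m}$.

Otherwise $|\alpha_2|\le n+1$ and $|\alpha|>2n+3$. We then put the first argument in $L^2$. The norm $\|D\partial^{\alpha_2}G\|_{\infty,\ell_\alpha+2m_0}$ is controlled by derivatives of order at most $2n+3$, and in $\cF_{N,\ell}$ these carry at least the weight $\ell_\alpha+\bar m$.

So, as long as $G$ satisfies $(V_{\delta/2})$,
$$
\frac d{dt}\cF_{N_1,\ell}\lesssim(1+\cF_{N_1,0})^\nu\cF_{N_1,\ell},\qquad\frac d{dt}\cF_{N,\ell}\lesssim(1+\cF_{N-1,\ell+\bar m})^\nu\cF_{N,\ell}\quad(N>N_1).
$$
By \eqref{point}, $\cF_{N_1,0}$ also controls $\partial_tG$ on $|v|\le2/\delta$. Hence $(V_{\delta/2})$ and a bound for $\cF_{N_1,0}$ persist on an interval of the stated length. By induction, every $\cF_{N,\ell}$ is bounded on that interval, uniformly in $\ep$. We let $\ep\to0$ along a subsequence.
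\end{proof}

\subsection{The initial trace}
The next lemma excludes a loss of energy at $t=0$. It is what allows us to work with weak convergence of the data.

\begin{lemma}\label{trace}
Let $2\le r<\infty$. Let $u\in C^\infty((0,T_0];\cS)$ be bounded in the norms $\|\cdot\|_{2,n}$ and $\|\cdot\|_r$, with $u(t)\rightharpoonup u_0$ as $t\to0$. Suppose that for some $e\in L^2(0,T_0)$ and all $f$,
$$
\|Du\|_2\le e(t),\qquad|(Yu,f)|\le e(t)\|Df\|_r.
$$
Then $\liminf_{t\to0}\|u(t)\|_2\le\|u_0\|_2$.
\end{lemma}

\begin{proof}
For a real and even $\phi(\xi,\eta)\in C_c^\infty(\R^{2n})$ and $\lambda\ge1$, let $P_\phi$ be the multiplier with symbol $\phi(k/\lambda^{1+2s},\eta/\lambda)$. Its kernel is integrable, uniformly in $\lambda$, and Minkowski's inequality gives $\|DP_\phi u\|_r\lesssim\lambda^s$. Let $\beta(T)=\|e\|_{L^2(0,T)}$. By \eqref{mult}, for $t\le T$,
\begin{equation}\label{t1}
\Big|(P_\phi u,u)(t)-(P_\phi u_0,u_0)+\lambda^{2s}\int_0^t(P_{\xi\cdot\nabla_\eta\phi}u,u)\Big|\lesssim\lambda^sT^{1/2}\beta(T).
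\end{equation}
Here we used that $\hat u(t)\to\hat u_0$ pointwise and boundedly. We also have
\begin{equation}\label{t2}
\lambda^{2s}\int_0^Tdt\,\|\ind_{|\eta|\ge\lambda}u\|_2^2\lesssim\beta(T)^2.
\end{equation}

First take $\phi=\chi(\xi/8)\chi(\eta)\,\xi\cdot\eta$. For $|\eta|\le1$ we have $\xi\cdot\nabla_\eta\phi=|\xi|^2\chi(\xi/8)$. So \eqref{t1} and \eqref{t2} give
$$
\lambda^{2s}\int_0^Tdt\,\|\ind_{1\le|k|/\lambda^{1+2s}\le8}\,u\|_2^2\lesssim1+\lambda^sT^{1/2}.
$$
Fix $\varrho\ge1$, and define $\lambda$ by $\lambda^{2s}T=\varrho$. Apply the last bound with $2^j\lambda$ for all $j\ge0$, and add \eqref{t2}. We find that the frequencies with $|k|\ge\lambda^{1+2s}$ or $|\eta|\ge\lambda$ contribute $O(\varrho^{-1/2})$ to $\frac1T\int_0^T\|u\|_2^2$.

For the remaining frequencies take $\phi=\chi(\xi)\chi(\eta)$. Now $\xi\cdot\nabla_\eta\phi$ vanishes for $|\eta|\le1$. By \eqref{t1} and \eqref{t2},
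$$
\frac1T\int_0^Tdt\,\|u\|_2^2\le\|u_0\|_2^2+C\varrho^{1/2}\beta(T)+C\beta(T)^2+C\varrho^{-1/2}.
$$
Let $T\to0$, and then let $\varrho\to\infty$.
\end{proof}

\subsection{Local Existence}
\begin{proof}[Proof of Theorem \ref{local}]
Take $a_0=(a+a')/2$, and let $T\le\min\{(a_0-a')/2,\,a_0/4\}$. Truncating and mollifying $F_0$, we obtain nonnegative data $F_0^j\in C_c^\infty$ which satisfy $(V_{\delta/2})$. The corresponding $G_0^j$ converge to $G_0=e^{a_0\ang v^2}F_0$ in every norm $\|\cdot\|_{p,\ell}$, with bounds which are uniform over $\cK(a,A,\delta)$.

We use Lemma \ref{reg} to start each solution, and Proposition \ref{smooth} with $N=N_0$ to bound it. Restarting at time $t_0$ only replaces $a_0$ by $a_0-t_0$. By \eqref{high} and the lower bound $(V_{\delta/8})$, Lemma \ref{reg} can therefore be applied repeatedly with a uniform time step. So the $G^j$ exist on a common interval $[0,T]$ and satisfy \eqref{boot}. By \eqref{Lq} and \eqref{energy},
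\begin{equation}\label{unif}
\sup_{t\le T}\|G^j(t)\|_{p,\ell}\le C_\ell\ \text{ for every }\ell,\qquad\cE_{[0,T]}(G^j)\le C.
\end{equation}
Away from $t=0$, \eqref{boot} and \eqref{unif} bound every norm $\|G^j\|_{q,\ell}$ with $2\le q<\infty$. We may then apply Proposition \ref{smooth} with any $N$, starting from any positive time. It follows that the $G^j$ are bounded in $C^\infty([t_0,T];\cS)$ for each $t_0>0$. A subsequence converges to a nonnegative smooth solution $G$ on $(0,T]$, which obeys the same bounds.

Let $\frac1r=\frac12-\frac1p$, so that $2<r\le p$. Lemma \ref{tri} and \eqref{unif} give
$$
|(YG^j,f)|\lesssim(1+\|DG^j\|_{2,m_0})\|Df\|_r,
$$
and the same holds for $G$. Hence $|(G^j(t)-G_0^j,f)|\le C_ft^{1/2}$ for every test function $f$, and so $G(t)\rightharpoonup G_0$ as $t\to0$. By \eqref{Lq} we have $\frac d{dt}\|G\|_2^2\lesssim t^{-1/2}$, so $\|G(t)\|_2$ has a limit as $t\to0$. By Lemma \ref{trace}, this limit is at most $\|G_0\|_2$. Therefore $G(t)\to G_0$ strongly in $L^2$, and $F=MG$ is a solution in the class \eqref{class}.

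The bound for $DG$ in \eqref{boot} is preserved when $a_0$ is decreased. So by Proposition \ref{uniq}, any other solution agrees with $F$ for a short time. The set of times up to which they agree is closed, and Proposition \ref{uniq} applies again from any positive time. This proves uniqueness.

Finally, suppose that $F_0^j\rightharpoonup F_0$ in $\cK(a,A,\delta)$. The corresponding solutions satisfy all of the uniform bounds above. The compactness argument used only the weak convergence of the data. So every subsequence has a further subsequence converging in $C^\infty((0,T];\cS)$ to a solution with datum $F_0$. By uniqueness, the whole sequence converges.
\end{proof}

\subsection{Global Existence and Rapid Decay}
\begin{proof}[Proof of Theorem \ref{main}]
Enlarging $K$ and $\ell$, we may assume that $\ell\ge K\ge2n+4$. Fix $a'\in(1/4,a)$, and let $T\le1$ be given by Theorem \ref{local}. We claim that
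$$
\big\|\mu^{-1/2}(F(T)-\mu)\big\|_{H^K_{\ell+\rho}}
$$
is as small as we wish when $\eta_0$ is small.

If not, there are data $F_0^j\in\cK(a,A,\delta)$, tending to $\mu$ in $H^{-1}$, for which this norm stays away from zero. These data converge weakly, so $\mu\in\cK(a,A,\delta)$. The solution with datum $\mu$ is $\mu$ itself. By Theorem \ref{local}, $e^{a'|v|^2}(F^j(T)-\mu)\to0$ in $\cS$. Since $a'>1/4$, this is a contradiction.

The solution is smooth on $(0,T]$ and is continuous at $t=0$ in a Gaussian weighted $L^2$ norm. So $F(T)$ satisfies \eqref{cons}. Theorem \ref{GSthm} now continues the solution to $[T,\infty)$, with the stated decay.

For $t\ge T$, the function $f$ is bounded in $H^K$ and is uniformly small in $L^\infty$. Thus the extended function is a global solution in the class \eqref{class}. Moreover, $F(t)\in\cK(1/8,A',\delta')$ for all $t\ge T$, with fixed $A'$ and $\delta'$. Applying Theorem \ref{local} from each such time shows that $F$ is smooth and that it is the only global solution.
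\end{proof}

\end{document}
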